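# Galois action on height zero characters and the Isaacs–Navarro conjectures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the blockwise Galois conjecture of Isaacs and Navarro for every prime $p\ge5$, and for $3$-blocks of maximal defect. For $p\ge 11$ we prove it jointly with their conjecture on congruences of character degrees. As an application, we confirm the conjectured description of groups with $2$-generated Sylow $3$-subgroups by Galois action on the principal block.

## Introduction

Fix a prime $p$. For $e\ge1$, let $\sigma_e$ be the automorphism of $\mathbb Q^{ab}$ that is trivial on roots of unity of order prime to $p$ and raises those of $p$-power order to the power $1+p^e$. These automorphisms relate the characters of a block to the generation of its defect group. Rizo, Schaeffer Fry and Vallejo [RSV20] showed that, for $p\le3$, a nontrivial Sylow $p$-subgroup is cyclic exactly when $\sigma_1$ fixes $p$ height zero characters of the principal block. They also described the $\sigma_1$-fixed height zero characters of any block with normal defect group, and left open what happens in general for $p>3$.

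Behind results of this kind is Conjecture D of Isaacs and Navarro [IN02], which says that such counts can always be made in the normalizer of the defect group. Our main result proves it for $p\ge5$. We write $\mathrm{Irr}_0(B)$ for the set of height zero characters of a block $B$.

**Theorem A.** *Let $p$ be odd, let $B$ be a $p$-block of a finite group $G$ with defect group $D$, and let $b$ be its Brauer correspondent in $N_G(D)$. If $p=3$, assume that $D$ is a Sylow subgroup. Then, for every $e\ge1$,*
$$|\mathrm{Irr}_0(B)^{\sigma_e}|=|\mathrm{Irr}_0(b)^{\sigma_e}|.$$

This is the part of the Alperin–McKay–Navarro conjecture [Nav04] considered in [RSV20]. The block-free version was proved by Ruhstorfer and Schaeffer Fry [RS25], following the proof of the McKay conjecture by Cabanes and Späth [CS26]. The Alperin–McKay–Navarro conjecture was recently reduced to simple groups by Chen [Che26]. For large $e$, Theorem A is the Alperin–McKay equality, which we do not assume.

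Conjectures A and B of [IN02] predict congruences between character degrees. We obtain them simultaneously with Theorem A.

**Theorem B.** *If $p\ge11$, there is a $\sigma_1$-equivariant bijection $\chi\mapsto\chi'$ from $\mathrm{Irr}_0(B)$ to $\mathrm{Irr}_0(b)$ such that*
$$\chi(1)_{p'}\equiv\pm|G:N_G(D)|_{p'}\,\chi'(1)_{p'}\pmod p .$$

Part (a) of the next result identifies the invariant of [RSV20] for $p>3$. Part (b) was conjectured in [NRSV21], and one implication was proved in [KMRS26].

**Corollary C.** *(a) If $p\ge5$, then $|\mathrm{Irr}_0(B)^{\sigma_1}|$ is the number of irreducible characters of $b$ with $\Phi(D)$ in their kernel. In particular, it is at most $|D:\Phi(D)|$.*

*(b) Let $P\in\mathrm{Syl}_3(G)$ and let $B_0$ be the principal $3$-block. Then $|P:\Phi(P)|=9$ if, and only if, $|\mathrm{Irr}_0(B_0)^{\sigma_1}|\in\{6,9\}$.*

The proofs use the Classification of Finite Simple Groups through the following statement. Goodness (Definition 1.3) is Späth's inductive Alperin–McKay condition [Spa13] together with compatibility with $\sigma_e$.

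**Theorem D.** *Let $p$ be odd, and let $b$ be a non-nilpotent $p$-block of the universal covering group of a nonabelian simple group, of maximal defect if $p=3$. Then $b$ is good for every $\sigma_e$. If $p\ge11$, it is good with residues.*

Without Galois action, the inductive condition is in the literature for types $A$, $B$ and $C$ when $p\ge5$ [Ruh22, BR23]. We treat the groups of Lie type almost uniformly, using two tools. The first is an extension theorem for the normalizer of an arbitrary Levi subgroup. It is reduced to $\mathrm{SL}_2$ through the Langlands–Shelstad formula for the Tits cocycle, in the spirit of their $\chi$-data [LS87]. The second is a congruence for Lusztig induction that detects the block, the height and the degree modulo $p$ at once. The surrounding framework is that of [Spa12, CS13, CS15, NS14]; see also [Ros24].

We do not treat $p=2$, $3$-blocks of smaller defect, or the other automorphisms in Navarro's conjecture. For $p\le7$ we rely on Breuer's computer verifications for sporadic groups [Bre] and on the preprint [RS25]. For the covers of ${}^2E_6(2)$ at $p=5$ we also use the preprint [OAI26]. None of these three is needed for $p\ge11$.

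In Section 1 we deduce Theorems A and B from Theorem D. Section 2 contains the extension theorem, and Section 3 deals with Lie type in non-defining characteristic. In Section 4 we treat the remaining simple groups and prove Corollary C.

## 1. Reducing to simple groups

Throughout, $p$ is odd and $\sigma=\sigma_e$. It acts with $p$-power order on every cyclotomic field, and it fixes every block. We call a block *admissible* if $p\ge5$ or the block has maximal defect. The *residue* $\mathrm{res}(\chi)$ of $\chi\in\mathrm{Irr}(G)$ is the class of $(|G|/\chi(1))_{p'}$ in $\mathbb F_p^\times/\{\pm1\}$. We write $\mathrm{bl}(\chi)$ for the block of $\chi$, $1_B$ for a block idempotent, and $\mathcal O$, $\Bbbk$ for the usual local ring and residue field.

### 1.1. Preliminaries

**Lemma 1.1.** *Let $K\lhd G$. If $\chi\in\mathrm{Irr}(G)$ is $\sigma$-fixed and has height zero, then every irreducible constituent $\theta$ of $\chi_K$ is $\sigma$-fixed.*

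*Proof.* Write $\theta^\sigma=\theta^g$ and $T=G_\theta$, and let $\xi\in\mathrm{Irr}(T)$ be the Clifford correspondent of $\chi$. Then $g$ normalizes $T$, has $p$-power order modulo $T$, and satisfies $\xi^g=\xi^\sigma$. So $U=T\langle g\rangle$ stabilizes $\mathrm{bl}(\xi)$, and the defect groups of $\mathrm{bl}(\xi^U)$ are $|U:T|$ times as large as those of $\mathrm{bl}(\xi)$. But $\mathrm{bl}(\xi^U)^G=\mathrm{bl}(\chi)$, whose defect is that of the character $\xi$. Hence $U=T$. ∎

Let $B$ have defect group $D$, and choose a source idempotent $i$ with unramified coefficients. For $\chi\in\mathrm{Irr}(B)$, the number
$$\omega_\chi(\mathrm{Tr}_D^G i)=|G:D|\,\chi(i)/\chi(1)\tag{1.1}$$
is a unit, and its reduction can be computed in $N_G(D)$ from $\mathrm{Br}_D(i)$ (see [The95]). In particular, $p\nmid\chi(i)$ exactly when $\chi$ has height zero.

**Lemma 1.2.** *Let $K\lhd X$ and $Y/K\in\mathrm{Syl}_p(X/K)$. Suppose that $\theta\in\mathrm{Irr}(K)$ is $\sigma$-fixed, has height zero and extends to $X$. Let $\hat D$ be a defect group of the block of $Y$ covering $\mathrm{bl}(\theta)$. If $\hat D\cap K$ has a complement $Q$ in $\hat D$, then $\theta$ has a $\sigma$-fixed extension to $X$.*

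*Proof.* An extension $\xi$ to $Y$ has height zero, so $x\mapsto\xi(ix)$ is a character of $Q$ of $p'$-degree. By Gallagher's theorem, exactly one $\xi$ makes its determinant trivial. This $\xi$ is $\sigma$-fixed.

Now let $\hat\theta$ be an extension to $X$. Then $\hat\theta^\sigma=\mu\hat\theta$, where $\mu$ is a linear character of $X/K$ of $p$-power order. By the first paragraph, $\mu_Y$ is the $p^e$th power of a linear character of $Y/K$. By transfer, $\mu=\nu^{p^e}$ for a linear character $\nu$ of $X/K$ of $p$-power order. Then $\nu^{-1}\hat\theta$ is $\sigma$-fixed. ∎

We recall some notions from [NS14]. Let $K\lhd A=KH$, $M=K\cap H$ and $C_A(K)\le H$. Let $\theta\in\mathrm{Irr}(K)$ and $\varphi\in\mathrm{Irr}(M)$ be $H$-invariant. A *central isomorphism* from $(A,K,\theta)$ to $(H,M,\varphi)$ is a pair $(\mathcal P,\mathcal P')$ of associated projective representations with the same factor set and the same scalars on $C_A(K)$. We take the factor set to consist of roots of unity, and the matrices to have entries in $\mathbb Q^{ab}$.

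For $K\le J\le A$, such a pair gives a bijection $\chi\mapsto\chi'$ from $\mathrm{Irr}(J|\theta)$ to $\mathrm{Irr}(J\cap H|\varphi)$. It is a *block isomorphism* if $H$ contains the centralizer in $A$ of a defect group of $\mathrm{bl}(\varphi)$, and $\mathrm{bl}(\chi')^J=\mathrm{bl}(\chi)$ always holds.

If $\theta$ is $\sigma$-fixed, then $\mathcal P^\sigma$ is similar to $\mu_{\mathcal P}\mathcal P$ for a unique function $\mu_{\mathcal P}$ on $A/K$. Its values are roots of unity, and iterating $\sigma$ shows that they have $p$-power order. We call $(\mathcal P,\mathcal P')$ *$\sigma$-compatible* if neither $\theta$ nor $\varphi$ is $\sigma$-fixed, or if both are and $\mu_{\mathcal P}=\mu_{\mathcal P'}$. In the second case $\chi\mapsto\chi'$ commutes with $\sigma$.

**Definition 1.3.** Let $b$ be a block of a quasisimple group $G$ with defect group $D$, and let $\Gamma=\mathrm{Aut}(G)_{D,b}$. We call $b$ *good* if there are

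- a $\Gamma$-stable subgroup $N$ with $N_G(D)\le N<G$, in which $b$ has Brauer correspondent $b'$,
- a $\Gamma$-equivariant bijection $\chi\mapsto\chi'$ from $\mathrm{Irr}_0(b)$ to $\mathrm{Irr}_0(b')$, and
- $\sigma$-compatible block isomorphisms from $(G\rtimes\Gamma_\chi,G,\chi)$ to $(N\rtimes\Gamma_\chi,N,\chi')$.

It is *good with residues* if, in addition, $\mathrm{res}(\chi')=\mathrm{res}(\chi)$.

Block isomorphisms pass to direct products, to wreath products, and to central quotients of perfect groups. By the butterfly theorem, they also pass to any overgroup inducing the same automorphisms [NS14, §§4–6]. In each construction the new $\mathcal P$ and $\mathcal P'$ are built from the old ones by one formula, involving tensor products, permutation matrices and a common scalar function. So these constructions preserve $\sigma$-compatibility (compare [NSV20, §2]).

The group $R$ below is a form of Dade's ramification group.

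**Lemma 1.4.** *Let $(\mathcal P,\mathcal P')$ be a central isomorphism. Suppose that $\mathrm{bl}(\theta)$ and $\mathrm{bl}(\varphi)$ are Brauer correspondents with defect group $D$, and that $N_A(D)\le H$. Then there are $R\lhd A$ with $KC_A(K)\le R\le KC_A(D)$ and an $A$-invariant linear character $\varepsilon$ of $R/KC_A(K)$, of $p'$-order, with the following properties.*

*(a) If $\varepsilon$ extends to $A$, then multiplying $\mathcal P'$ by an extension of $p'$-order gives a block isomorphism. This does not affect $\sigma$-compatibility.*

*(b) If $\mathrm{bl}(\chi')^J=\mathrm{bl}(\chi)$ holds for all $J$ in an interval $K\le J\le J_0$, then $\varepsilon$ is trivial on $R\cap J_0$.*

*Proof.* Let $\mathcal C=(\Bbbk A)^K$, graded by $A/K$. For a $K$-orbit sum $c$, the matrices $\mathcal P(c)$ and $\mathcal P'(c\cap H)$ are integral scalars. Reducing them gives linear maps $\omega,\omega':\mathcal C\to\Bbbk$. By [NS14, Theorem 4.4], the pair is a block isomorphism exactly when $\omega=\omega'$.

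On homogeneous elements, $\omega$ is multiplicative up to the factor set. So is $\omega'$: by the min-max theorem, the scalar attached to an element of $(\Bbbk H)^M$ depends only on its image under the homomorphism $\mathrm{Br}_D$. Moreover, $\omega=\omega'$ on $Z(\Bbbk K)$.

Let $c$ and $c_1$ have the same degree, of order $n$. Both $c^n$ and $c^{n-1}c_1$ lie in $Z(\Bbbk K)$. Hence $\omega(c)\ne0$ if, and only if, $\omega'(c)\ne0$, and then $\omega(c)/\omega'(c)$ depends only on the degree. The degrees that occur form a normal subgroup $R/K$, on which this ratio is an invariant homomorphism. Let $\varepsilon$ be its lift. Then (a) is clear, and (b) follows by taking $J/K$ cyclic. ∎

**Lemma 1.5.** *If $\theta$ and $\varphi$ are $\sigma$-fixed and $A/KC_A(K)$ is a $p'$-group, then every central isomorphism is $\sigma$-compatible.*

*Proof.* The functions $\mu_{\mathcal P}$ and $\mu_{\mathcal P'}$ have the same coboundary and agree on $C_A(K)$. Their quotient is therefore a linear character of $A/KC_A(K)$ of $p$-power order. ∎

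### 1.2. The reduction

The argument follows the pattern of the reductions of Murai and Späth (see [Spa13]).

**Theorem 1.6.** *Let $B$ be an admissible block of $G$ with defect group $D$ and Brauer correspondent $b$. Suppose that, for each nonabelian simple group involved in $G$, the non-nilpotent admissible blocks of its universal cover are good. Let $Z\le Z(G)$ and $\nu\in\mathrm{Irr}(Z)$. Then $\mathrm{Irr}_0(B|\nu)$ and $\mathrm{Irr}_0(b|\nu)$ contain equally many $\sigma$-fixed characters. If those blocks are good with residues, this holds for each residue separately.*

*Proof.* Write $n(B)$ and $n(b)$ for the numbers to be compared. We use induction on $|G:Z(G)|$, and we may take $Z=Z(G)$. For $N_G(D)\le H\le G$, let $B_H$ be the Brauer correspondent of $B$ in $H$. If $H<G$, then $n(B_H)=n(b)$ by induction.

**Step 1.** *We may assume that every block of a normal subgroup covered by $B$ is $G$-stable.* The Fong–Reynolds correspondence is compatible with the Brauer correspondence. It is given by induction of characters, so it preserves heights and residues and commutes with $\sigma$.

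**Step 2.** *We may assume that $G=KN_G(D)$ whenever $Z<K\lhd G$.* Put $H=KN_G(D)$. We show that $n(B)=n(B_H)$. Let $c$ be the block of $K$ covered by $B$. The block $\hat c$ of $KD$ covering $c$ has defect group $D$, so $H=N_G(KD)$ by the Frattini argument. By Lemma 1.1, only characters above $\sigma$-fixed $\theta\in\mathrm{Irr}(c)$ contribute.

Fix such a $\theta$, and put $T=G_\theta$. Divide an associated projective representation $\mathcal P$ by $p^e$th roots of the values of $\mu_{\mathcal P}$. This makes $\mu_{\mathcal P}=1$. Its factor set then defines a central extension $\hat T$ of $T$ to which $\theta$ has a $\sigma$-fixed extension $\hat\theta$. Put $T^*=\hat T/K$. The equation $\xi=\hat\theta\xi^*$ gives a $\sigma$-equivariant bijection between $\mathrm{Irr}(T|\theta)$ and the characters of $T^*$ over a fixed central character. It multiplies residues by a constant, and the same holds for all groups between $K$ and $T$.

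Let $Q/K$ be the image in $T/K$ of a defect group of $\mathrm{bl}(\xi^*)$. Let $\psi\in\mathrm{Irr}(N_T(Q)|\theta)$ be such that $\psi^*$ lies in the Brauer correspondent of $\mathrm{bl}(\xi^*)$. Multiplication by $\hat\theta$ respects block induction [NS14, §2], so
$$\mathrm{bl}(\psi)^G=\mathrm{bl}(\xi^G).$$
The image modulo $K$ of a defect group of $\mathrm{bl}(\psi)$ contains $Q/K$. So if $\xi^G\in B$, then $Q$ is conjugate into $KD$. Comparing degrees, $\xi^G$ then has height zero exactly when $\theta$ and $\xi^*$ have height zero and $Q$ is conjugate to $KD$.

Apply induction to the blocks of $T^*$, and conjugate each pair $(\theta,Q)$ so that $Q=KD$. We find that $n(B)$ counts the $\sigma$-fixed $\psi\in\mathrm{Irr}(H_\theta|\theta)$ such that $\mathrm{bl}(\psi)^G=B$ and $\psi^*$ has height zero in a block whose defect group has image $KD/K$. Here $\theta$ runs over the $H$-orbits of $\sigma$-fixed, $D$-invariant members of $\mathrm{Irr}_0(c|\nu)$.

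For such $\psi$, a defect group of $\mathrm{bl}(\psi^H)$ has order at most $|D|$ and contains a defect group of $\hat c$. So $\mathrm{bl}(\psi^H)=B_H$, by Brauer's first main theorem. The same description, applied to $B_H$, shows that we have counted $n(B_H)$.

We may assume that $G$ is nonabelian. Let $K$ be the Fitting subgroup if this is not central, and otherwise the product of a conjugacy class of components. Let $c$ be the block of $K$ covered by $B$.

**Step 3.** *We may assume that $c$ is not nilpotent.* Otherwise, by Step 2, $B$ covers a nilpotent block of $KD\lhd G$ with the same defect group $D$. By the Külshammer–Puig theorem [KP90], $B$ is then inertial. That is, for source idempotents with $\mathrm{Br}_D(i)=\mathrm{Br}_D(i')$, we have
$$i\mathcal OGi\cong\mathrm{End}_{\mathcal O}(U)\otimes i'\mathcal ON_G(D)i'.$$
Here $U$ is an endo-permutation module for $D/Z_p$ of determinant $1$ and rank $\equiv\pm1\pmod p$.

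The resulting bijection of characters preserves heights and central characters. It changes the generalized decomposition numbers only by signs [The95, §52], so it commutes with $\sigma$. By (1.1), it preserves the residues of height zero characters. Thus $n(B)=n(b)$.

**Final Step.** Now $K$ is a central quotient of a direct power of the universal cover of a simple group, and $c$ comes from good blocks. Use the constructions recalled after Definition 1.3. They give $M<K$, the group $H=MN_G(D\cap K)<G$, and an $H$-equivariant bijection $\theta\mapsto\theta'$ from $\mathrm{Irr}_0(c)$ to $\mathrm{Irr}_0(c_M)$. They also give $\sigma$-compatible block isomorphisms from $(G_\theta,K,\theta)$ to $(H_\theta,M,\theta')$.

Compose these with the Clifford correspondence. For $\sigma$-fixed $\theta$ we obtain $\sigma$-equivariant bijections $\mathrm{Irr}(G|\theta)\to\mathrm{Irr}(H|\theta')$. They preserve defects, respect block induction, and preserve residues if $\theta\mapsto\theta'$ does. Height zero characters lie over height zero characters. So Lemma 1.1 and the Harris–Knörr theorem give $n(B)=n(B_H)$. ∎

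The subgroups of $\langle\sigma_1\rangle$, acting on a cyclotomic field, are the groups $\langle\sigma_e\rangle$. Hence Theorem D and Theorem 1.6 imply Theorems A and B.

## 2. Normalizers of Levi subgroups

### 2.1. Set-up

Let $\mathbf G$ be a simple, simply connected algebraic group in characteristic $\ell\ne p$, with a fixed pinning. Let $\mathbf E$ be the group of abstract automorphisms generated by the standard Frobenius map $F_\ell$ and the graph automorphisms, including the exceptional ones. It has a degree homomorphism onto $\mathbb Z$ with finite kernel. Fix $F\in\mathbf E$ of positive degree, and put $G=\mathbf G^F$ and $E=C_{\mathbf E}(F)/\langle F\rangle$. Then
$$GE=C_{\mathbf G\rtimes\mathbf E}(F)/\langle F\rangle .$$

Choose a regular embedding $\mathbf G\le\tilde{\mathbf G}$ to which $\mathbf E$ extends, with $\tilde{\mathbf G}=\mathrm{GL}_n$ in type $A$. Put $\tilde G=\tilde{\mathbf G}^F$, $A=\tilde G\rtimes E$ and $\mathrm{Lin}=\mathrm{Irr}(\tilde G/G)$. If $G$ is quasisimple, then $A$ induces all its automorphisms and $C_A(G)=Z(\tilde G)$.

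For an $F$-stable Levi subgroup $\mathbf L$, put $\tilde{\mathbf L}=\mathbf LZ(\tilde{\mathbf G})$, $L=\mathbf L^F$, $\tilde L=\tilde{\mathbf L}^F$ and $L_0=[\mathbf L,\mathbf L]^F$. Let $N$, $\tilde N$ and $\hat N$ be the normalizers of $\mathbf L$ in $G$, $\tilde G$ and $GE$. By a theorem of Lusztig, restriction from $\tilde L$ to $L_0$ is multiplicity-free.

We call $\psi\in\mathrm{Irr}(N)$ *standard* if $(\tilde N\hat N)_\psi=\tilde N_\psi\hat N_\psi$ and $\psi$ extends to $\hat N_\psi$. The case $\mathbf L=\mathbf G$ defines standard characters of $G$. We use the following theorem of Cabanes and Späth, completed in [Spa25] (see [CS26, §2]).

**Theorem 2.1.** *There is an $E$-stable set of representatives for the $\tilde G$-orbits on $\mathrm{Irr}(G)$ that consists of standard characters.*

We also use the following consequence of tensor induction.

**Lemma 2.2.** *Let $Y=Y_1\times\dots\times Y_n$ be a finite normal subgroup of a group $X$ that permutes the factors. Let $\theta=\theta_1\times\dots\times\theta_n\in\mathrm{Irr}(Y)$ be $X$-invariant. If each $\theta_j$, inflated to $Y$, extends to the stabilizer of the index $j$, then $\theta$ extends to $X$.*

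*Proof.* Tensor induce one extension for each orbit of indices, and multiply. ∎

### 2.2. The extension theorem

**Proposition 2.3.** *There is a subgroup $V$ with $\hat N=LV$ and $S:=V\cap\tilde L\le Z(\mathbf L)$ such that:*

*(a) $V$ and $F$ preserve a pinning of $[\mathbf L,\mathbf L]$;*

*(b) every $\theta\in\mathrm{Irr}(S)$ has an extension $\hat\theta$ to $V_\theta$, and $\theta\mapsto\hat\theta$ can be chosen to commute with $V$ and with $\sigma$.*

*Proof.* Let $W$ be the Weyl group, and write $w\mapsto\dot w$ for the Tits section, extended to $W\rtimes\mathbf E$. Let $\mathbf L_I$ be a standard Levi subgroup conjugate to $\mathbf L$, and let $\mathcal W$ be the stabilizer in $W\rtimes\mathbf E$ of the set $I$ of simple roots. For $w\in\mathcal W$, the element $\dot w$ preserves the pinning of $\mathbf L_I$. By Lang's theorem, we may replace $(\mathbf L,F)$ by the conjugate pair $(\mathbf L_I,\dot f)$ for some $f\in\mathcal W$.

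By [LS87, Lemma 2.1.A],
$$\dot u\,\dot v=\Big(\prod_{\alpha>0,\ u^{-1}\alpha<0,\ (uv)^{-1}\alpha>0}\alpha^\vee(-1)\Big)\,\dot{(uv)}.\tag{2.1}$$
Let $\Sigma$ be the set of $W_I$-orbits of roots outside $\mathbf L_I$. The roots in $a\in\Sigma$ have a common sign and length, and $a^\vee=\sum_{\alpha\in a}\alpha^\vee$ is a cocharacter of $Z(\mathbf L)$. For $w\in\mathcal W$ we have ${}^wa^\vee(t)=(wa)^\vee(t^{q(w,a)})$, where $q(w,a)$ is an integral power of $\ell$. Hence $\mathcal W$ acts on the torus
$$\mathbf S=\{(t_a)_{a\in\Sigma}: t_{-a}=t_a^{-1}\},$$
and $\pi(t)=\prod_{a>0}a^\vee(t_a)$ is an equivariant homomorphism $\mathbf S\to Z(\mathbf L)$.

Define $c(u,v)\in\mathbf S$ to have $a$-coordinate $-1$ if $u^{-1}$ changes the sign of $a$ and $v^{-1}$ changes the sign of $u^{-1}a$, and $1$ otherwise. This is a $2$-cocycle, being the cup square of the $1$-cocycle that records sign changes. Let $\mathbf V$ be the corresponding extension of $\mathcal W$ by $\mathbf S$. By (2.1), the map $(t,w)\mapsto\pi(t)\dot w$ is a homomorphism.

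Put $\phi=(1,f)$ and $C=C_{\mathbf V}(\phi)$. By Lang's theorem in $\mathbf S$, the group $C$ maps onto $C_{\mathcal W}(f)$. Let $V$ be the image of $C$ in $\hat N$. Then $\hat N=LV$, $S=\pi(\mathbf S^\phi)$, and (a) holds.

We claim that every linear character $\theta$ of $\mathbf S^\phi$ extends to $C_\theta$. The group $\mathbf S^\phi$ is a direct product indexed by the $\phi$-orbits $O$ on the pairs $\{\pm a\}$. By Lemma 2.2, it suffices to extend a factor $\theta_O$ to the stabilizer of $(O,\theta_O)$ in $C$. Fix $\{\pm a\}\in O$ with $a>0$. This stabilizer is $\langle\phi\rangle X$, where $X$ is its subgroup fixing $\{\pm a\}$. Since $\phi$ is central, it suffices to extend to $X$.

In $\mathrm{SL}_2$, let $\mathbf T_1$ be the torus of matrices $h(t)=\mathrm{diag}(t,t^{-1})$, and let $n=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. On the stabilizer of $\{\pm a\}$ in $\mathbf V$, consider
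$$(t,w)\longmapsto h(t_a)\,n^jF_\ell^k,\qquad\text{where } wa=(-1)^ja,\quad j\in\{0,1\},\quad q(w,a)=\ell^k.$$
This is a homomorphism to $\mathbf T_1\langle n\rangle\rtimes\langle F_\ell\rangle$, because $n^2=h(-1)$. Let $\phi_a$ be the image of $\phi^{|O|}$. The homomorphism identifies the $O$-factor of $\mathbf S^\phi$ with $\mathbf T_1^{\phi_a}$, and maps $X$ into the centralizer of $\phi_a$.

After conjugation by $\mathbf T_1$, we have $\phi_a\in\langle n,F_\ell\rangle$. Its centralizer is then $\mathbf T_1^{\phi_a}\langle n,F_\ell\rangle$. As $\langle n,F_\ell\rangle$ is abelian, every linear character of $\mathbf T_1^{\phi_a}$ extends to its stabilizer in this group. This proves the claim.

Multiplying by a character that factors through the degree, we can make the extension trivial on $\phi$. Hence each $\theta\in\mathrm{Irr}(S)$ extends to $V_\theta$. For $\theta$ of $p'$-order, choose $V$-equivariantly an extension of $p'$-order. For $\theta$ of $p$-power order, the formula $(t,w)\mapsto\theta(\pi(t_p))$ gives a canonical extension, since $c$ has coordinates $\pm1$. In general, take the product of the extensions of $\theta_{p'}$ and $\theta_p$. ∎

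Let $\mathcal Z$ be the set of $\mu\in\mathrm{Irr}(\tilde L)$ that lie over a defect zero character of $L_0$. Put $W(\mu)=\tilde N_\mu/\tilde L$, viewed as a subgroup of $\hat N/L$. If $\Lambda(\mu)$ is an extension of $\mu$ to $\tilde N_\mu$, the characters of $\tilde N$ over $\mu$ are the
$$\tilde\psi_{\mu,\eta}=(\Lambda(\mu)\eta)^{\tilde N},\qquad \eta\in\mathrm{Irr}(W(\mu)).$$

**Theorem 2.4.** *For $\mu\in\mathcal Z$ one can choose an extension $\Lambda(\mu)$ and an irreducible constituent $\underline\mu$ of $\mu_L$ with the following properties.*

*(a) The map $\Lambda$ commutes with $\tilde N\hat N$, with $\mathrm{Lin}$ and with $\sigma$.*

*(b) Distinct constituents of $\mu_L$ are not $N$-conjugate, and $\underline{\mu\tau}=\underline\mu\,\tau_L$ for $\tau\in\mathrm{Irr}(\tilde L/L_0)$.*

*(c) Suppose that $\eta$ extends to the stabilizer of $(W(\mu),\eta)$ in $\hat N/L$. Then the restriction of $\tilde\psi_{\mu,\eta}$ to $N$ is multiplicity-free, and has a standard constituent over $\underline\mu$.*

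*Proof.* The group $L_0$ is a direct product of groups as in Theorem 2.1, and $\tilde L$ induces all its diagonal automorphisms. By Proposition 2.3(a), the stabilizer in $V$ of a factor acts on it by graph and field automorphisms. So Theorem 2.1 and Lemma 2.2 give a $V$-stable set $\mathcal T$ of representatives for the $\tilde L$-orbits on $\mathrm{Irr}(L_0)$, such that each $\mu_0\in\mathcal T$ extends to $L_0\rtimes(V/S)_{\mu_0}$. For $\mu_0$ of defect zero, Lemma 1.2 lets us take the extension $\hat\mu_0$ to be $\sigma$-fixed. We choose these extensions $V$-equivariantly.

Put $L_1=L_0S$. Each $\mu\in\mathcal Z$ lies over exactly one character $\mu_1=\mu_0\cdot\theta$ of $L_1$ with $\mu_0\in\mathcal T$. The formula $\hat\mu_1(xv)=\hat\mu_0(x,vS)\,\hat\theta(v)$ defines an extension of $\mu_1$ to $L_0V_{\mu_1}$. Let $\underline\mu$ be the constituent of $\mu_L$ over $\mu_1$. Part (b) follows, because $N\le LV$ and $\mathcal T$ is $V$-stable.

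Let $(J,\xi)$ be $(L,\underline\mu)$ or $(\tilde L,\mu)$. Then $V_\xi\le V_{\mu_1}$. Inducing $\hat\mu_1$ from $L_1V_\xi$ to $JV_\xi$ gives a character whose restriction to $J$ contains $\xi$ once. So $\xi$ has a unique extension $\hat\xi$ to $JV_\xi$ that lies over the restriction of $\hat\mu_1$. Let $\Lambda(\mu)$ be the restriction of $\hat\mu$ to $\tilde N_\mu$. Part (a) follows from this uniqueness, since $\mathrm{Lin}$ is trivial on $L_1(V\cap G)$.

For (c), note that $V_{\underline\mu}$ is the stabilizer in $V$ of the $\mathrm{Lin}$-orbit of $\mu$. It normalizes $W(\mu)$, and $W(\mu)$ has abelian quotient in $N_{\underline\mu}/L$. Put $V'=V_{\underline\mu,\eta}$, and let $\hat\eta$ extend $\eta$ to $LV'/L$.

The part of $(\tilde\psi_{\mu,\eta})_N$ over $\underline\mu$ is induced from $\hat{\underline\mu}\cdot\eta^{N_{\underline\mu}/L}$. It is multiplicity-free, because $\eta$ extends to its stabilizer. By Mackey's formula, $(\hat{\underline\mu}\,\hat\eta)^{NV'}$ restricts to one of its irreducible constituents $\psi$. By (a), $NV'$ is the stabilizer in $\hat N$ of the $\mathrm{Lin}$-orbit of $\tilde\psi_{\mu,\eta}$, and so of the $\tilde N$-orbit of $\psi$. Hence $\psi$ is standard. ∎

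## 3. Groups of Lie type in non-defining characteristic

We prove Theorem D by induction on the order of the simple group. Thus Theorem A holds for groups involving only smaller simple groups. For $p\ge5$ those simple groups also satisfy the inductive Alperin–McKay condition, since it is known for nilpotent blocks [KS16].

In this section $G=\mathbf G^F$ is quasisimple and $b$ is a non-nilpotent admissible block of $G$. We postpone two cases to Section 4:

- **(X1)** blocks of $E_8(q)$, or of a Suzuki or Ree group, with cyclic defect groups;
- **(X2)** $p=3$, and $G$ is $\mathrm{SL}_3^\epsilon(q)$ with $3\mid q-\epsilon$, or is of type $G_2$ or ${}^2F_4$.

Let $d$ be the order of $q$ modulo $p$. For ${}^2F_4$, read $\Phi_d$ as the relevant cyclotomic polynomial over $\mathbb Q(\sqrt2)$. We write $R$ for Lusztig induction from $\mathbf L$ to $\mathbf G$, or from $\tilde{\mathbf L}$ to $\tilde{\mathbf G}$.

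### 3.1. A test for height zero

The next lemma holds, with the same proof, for any connected reductive group.

**Lemma 3.1.** *Let $Z=Z(\mathbf L)^F_p$ and assume that $\mathbf L=C^\circ_{\mathbf G}(Z)$. Let $\lambda\in\mathrm{Irr}(L)$ satisfy $\lambda(1)_p=|L:Z|_p$, and let $\Psi$ be the sum of the irreducible characters of $\mathrm{bl}(\lambda)$. Then a unique block $b'$ of $N$ covers $\mathrm{bl}(\lambda)$.*

*Suppose that its defect group $D$ satisfies $N_G(D)\le N$. For $\chi\in\mathrm{Irr}(G)$ put $m(\chi)=[\chi,R\Psi]$. Then $p\nmid m(\chi)$ if, and only if, $\chi\in\mathrm{Irr}_0((b')^G)$. In that case*
$$|G:N_\Psi|\,\lambda(1)\,m(\chi)/\chi(1)\equiv1\pmod p.$$

*Proof.* Central idempotents of $\Bbbk N$ are supported on $C_G(Z)$, and $C_G(Z)/L$ is a $p$-group. So they are supported on $L$. This gives the uniqueness of $b'$, and $|N:D|_p=|N:N_\Psi|_p\lambda(1)_p$.

We first show that $m(\chi)\equiv[\chi_L,\Psi]\pmod p$. Let $\mathbf C\ge\mathbf L$ be connected, reductive and $F$-stable. Let $x\in Z$ and $\mathbf C'=C^\circ_{\mathbf C}(x)$. For an $\mathcal O$-combination $f$ of characters of $\mathbf C^F$, define $f_x$ on $\mathbf C'^F$ by $f_x(g)=f(xg)$. Since $x$ is a central $p$-element of $\mathbf C'^F$, the coefficients of $f_x$ and of the restriction of $f$ are congruent modulo the maximal ideal.

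Lusztig restriction commutes with generalized decomposition maps [CE04, Theorem 21.4]. So $({}^*R^{\mathbf C}_{\mathbf L}f)_x$ and ${}^*R^{\mathbf C'}_{\mathbf L}f_x$ agree on $p$-regular elements, outside which $\Psi$ vanishes. Hence
$$[{}^*R^{\mathbf C}_{\mathbf L}f,\Psi]\equiv[{}^*R^{\mathbf C'}_{\mathbf L}(f_{\mathbf C'^F}),\Psi].$$
Letting $x$ run through generators of $Z$ takes us from $\mathbf G$ down to $\mathbf L$. This proves the congruence.

Next, $\chi(1_{b'})=|N:N_\Psi|\lambda(1)[\chi_L,\Psi]$. As $1_{b'}$ is a trace from $D$ and $N_G(D)\le N$, we have $\mathrm{Br}_D(\mathrm{Tr}_N^G1_{b'})=\mathrm{Br}_D(1_{b'})$. So $|G:N|\chi(1_{b'})/\chi(1)\equiv1$ for $\chi\in(b')^G$. This proves all the assertions for such $\chi$.

Finally, let $\chi$ be arbitrary with $p\nmid m(\chi)$. The $b'$-part of a lattice affording $\chi$ has an indecomposable summand whose rank has $p$-part at most $|N:D|_p$. By Green's theorem this summand has vertex $D$, and by Nagao's theorem $\chi\in(b')^G$. ∎

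### 3.2. The local subgroup

Let $p\ge5$, and let $\tilde b$ be a block of $\tilde G$ covering $b$. By [CE99] and [KM15, Theorem A] (see also [KM23]), there are

- a semisimple $p'$-element $s$ of the dual group $\tilde G^*$,
- a $d$-split Levi subgroup $\mathbf K$ of $C_{\tilde{\mathbf G}^*}(s)$, and
- a $d$-cuspidal unipotent character $\beta$ of $\mathbf K^F$ with $\beta(1)_p=|[\mathbf K,\mathbf K]^F|_p$,

with the following property. Let $\mathbf L^*$ be the centralizer in $\tilde{\mathbf G}^*$ of the Sylow $\Phi_{dp^j}$-subtori, $j\ge0$, of $Z^\circ(\mathbf K)$. Let $\tilde{\mathbf L}$ be dual to $\mathbf L^*$, and let $\lambda\in\mathrm{Irr}(\tilde L)$ have Jordan label $(s,\beta)$. Then all constituents of $R\lambda$ lie in $\tilde b$.

The references use the larger Levi subgroup obtained from $j=0$ alone. Lusztig induction takes $\lambda$ to their character of that subgroup, up to sign. For ${}^2F_4$, the block has maximal abelian defect; here $\mathbf L$ is the maximal torus centralizing a defect group, and $\lambda$ is the canonical character.

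If $p=3$, let $\mathbf L$ be the maximal torus centralizing a Sylow $d$-torus. As (X2) is excluded, a Sylow $3$-subgroup $D$ of $N$ is Sylow in $G$, and $N_A(D)$ normalizes $\mathbf L$ ([Mal07, Theorem 5.14] and [CS13, §2]). Choose a linear character $\lambda$ of $\tilde L$ of $3'$-order such that the Brauer correspondent of $b$ in $N$ covers $\mathrm{bl}(\lambda_L)$. Here $\mathbf K=\mathbf L^*$ and $\beta=1$.

Put $\tilde Z=Z(\tilde{\mathbf L})^F_p$ and $Z=\tilde Z\cap G$. By construction, $\lambda(1)_p=|\tilde L:\tilde Z|_p=|L_0|_p$. The characters of $\mathrm{bl}(\lambda)$ are the $\lambda\hat t$ with $t\in Z(\mathbf L^*)^F_p$, and this last group is dual to $\tilde Z$.

If $z$ is central and $sz$ is conjugate to $s$, then $z$ is a $p'$-element. It follows that $\lambda\in\mathcal Z$, that $\mathrm{bl}(\underline\lambda)$ has defect group $Z$, and that $W(\lambda)$ has $p'$-index in $N_{\underline\lambda}/L$.

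**Proposition 3.2.** *We have $\mathbf L=C^\circ_{\mathbf G}(Z)$. If $b'$ is the block of $N$ over $\underline\lambda$ and $D$ is its defect group, then $N_A(D)\le\tilde N\hat N$.*

*Proof.* For $p=3$ only the first assertion remains. A root restricts on the Sylow $d$-torus to a relative root, which takes the value $2$ on its coroot. So no root is trivial on $Z$.

Let $p\ge5$, and put $\mathbf C=C^\circ_{\tilde{\mathbf G}}(\tilde Z)$. If $\mathbf C$ is a Levi subgroup, its centre is a subtorus of $Z(\tilde{\mathbf L})$ containing $\tilde Z$. It then contains all the $\Phi_{dp^j}$-subtori of $Z(\tilde{\mathbf L})$, whence $\mathbf C=\tilde{\mathbf L}$.

For good $p$, the group $\mathbf C$ is a Levi subgroup [CE04, Proposition 13.16]. For $E_8$ and $p=5$ the only alternative is type $A_4A_4$, with $|Z|=5$. In that case $W(\lambda)$ is a $5'$-group. By the degree formula of [BMM93, §5], $b$ then contains a character of defect one, and we are in (X1).

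If $p\nmid|Z(G)|$, then $\tilde Z=Z\times Z(\tilde G)_p$ and the first assertion follows. Otherwise $G=\mathrm{SL}_n^\epsilon(q)$ with $p\mid q-\epsilon$, and $\tilde L$ is a product of $m$ groups $\mathrm{GL}_k((\epsilon q)^{p^j})$ with $p\nmid k$. The determinant maps each of the $m$ cyclic factors of $\tilde Z$ onto the $p$-part of $C_{q-\epsilon}$. It follows that $Z$ and $\tilde Z$ have the same eigenspaces, unless $m=1$, or $m=2$ and $Z$ is central. In these two cases $b$ has the cyclic defect group $Z$ by [FS82], and $N_G(Z)/C_G(Z)$ is a $p$-group. So $b$ would be nilpotent.

For the second assertion, $W(\lambda)$ acts faithfully on the Sylow $d$-torus of $Z^\circ(\mathbf K)$. The $p$-torsion of the rational points of this torus is the reduction of a faithful $\mathbb Z_pW(\lambda)$-lattice. If $w\in W(\lambda)$ has order $p$, the kernel of $\Phi_p(w)$ is a nonzero pure sublattice, free over $\mathbb Z_p[\zeta_p]$. So $(w-1)^{p-2}$ is nonzero on $Z(\mathbf L^*)^F_p$, and hence on $\tilde Z$.

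Since $[\tilde Z,w]\le Z$ and $p\ge5$, we get $[Z,w,w]\neq1$. As $D/Z$ embeds in $W(\lambda)$, every abelian normal subgroup of $D$ lies in $Z$. So $Z$ is characteristic in $D$. ∎

### 3.3. The bijection

Let $\mathcal M$ be the union of the orbits of the $\lambda\hat t$ under $\hat N$ and $\mathrm{Lin}$.

**Proposition 3.3.** *There is an injection $\Omega:\mathrm{Irr}(\tilde N|\mathcal M)\to\mathrm{Irr}(\tilde G)$ that commutes with $\hat N$, $\mathrm{Lin}$ and $\sigma$, and satisfies*
$$R\mu=\sum_{\eta\in\mathrm{Irr}(W(\mu))}\pm\,\eta(1)\,\Omega(\tilde\psi_{\mu,\eta})\qquad(\mu\in\mathcal M).\tag{3.1}$$
*The hypothesis of Theorem 2.4(c) holds for all these $(\mu,\eta)$.*

*Proof.* For groups with connected centre, the Digne–Michel Jordan decomposition commutes with multiplication by linear characters, with automorphisms [CS13, Theorem 3.1], and with Galois automorphisms [SV20]. For ${}^2F_4$, see [Joh21].

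Let $\mu$ have label $(u,\beta)$, and put $\mathbf H=C_{\tilde{\mathbf G}^*}(u)$ and $\mathbf K=\mathbf H\cap\mathbf L^*$. Since $\mathbf K$ determines $\mathbf L^*$, duality identifies $W(\mu)$ with the relative Weyl group of $(\mathbf K,\beta)$ in $\mathbf H^F$. For the same reason, two members of $\mathcal M$ are $N$-conjugate exactly when their triples $(u,\mathbf K,\beta)$ are $\tilde G^*$-conjugate.

By [BMM93, Theorem 3.2], $R_{\mathbf K}^{\mathbf H}\beta=\sum_\eta\pm\eta(1)\rho_\eta$ with distinct unipotent characters $\rho_\eta$, and non-conjugate cuspidal pairs give disjoint sets. By [CS13, Theorem 3.4], the labelling $\eta\mapsto\rho_\eta$ can be chosen equivariantly for automorphisms. We choose it in terms of $(\mathbf H,\mathbf K,\beta)$ only, and give $\Omega(\tilde\psi_{\mu,\eta})$ the label $(u,\rho_\eta)$.

This map is injective, and it commutes with $\hat N$ and $\mathrm{Lin}$ by Theorem 2.4(a). The automorphism $\sigma$ replaces $u$ by another generator of $\langle u\rangle$, so it does not change $\mathbf H$. It fixes the unipotent characters (see [GM20, §4.5]), and also $\eta$, whose conductor is prime to $p$. So $\Omega$ commutes with $\sigma$.

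Equation (3.1) is the commutation of Jordan decomposition with Lusztig induction. This is automatic for uniform $\beta$, which covers $p=3$ and ${}^2F_4$. In general it holds by [GM20, Theorems 4.7.2 and 4.7.5] and [Tay18], with two provisos in type $E_8$.

First, $u$ may be isolated, with $\mathbf H$ of type $E_6A_2$ or $E_7A_1$. For $q>2$, the required decompositions are given in [KM13, Hol22], up to relabelling within the Lusztig series. This relabelling is harmless, since $E$ and $\sigma$ fix every character in these series.

Second, the Mackey formula is not available for $E_8(2)$. There, non-isolated $u$ are handled by transitivity through a proper Levi subgroup, and $u=1$ by [BMM93]. For the other $u$, the group $\mathbf H$ has only components of type $A$, or is of type ${}^2E_6\,{}^2A_2$. In the latter case non-cyclic defect forces $d\in\{3,4\}$ and $\beta=1$. So $\beta$ is uniform.

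It remains to extend $\eta$. Write $\hat N/L=C_{\mathcal W}(f)/\langle f\rangle$, as in Proposition 2.3. After rescaling by positive real numbers, $C_{\mathcal W}(f)$ acts through a finite group on the complexified cocharacter lattice of $Z(\mathbf L^*)$. On the eigenspace of $f$ for a root of $\Phi_d$, the group $W(\mu)$ acts faithfully as a reflection group. By the lists in [BMM93, §3], none of its irreducible factors is $G(3,3,3)$.

For every other irreducible reflection group $W_1$, the quotient $N_{\mathrm{GL}}(W_1)/W_1\mathbb C^\times$ is cyclic or $\mathfrak S_3$ [BMM99, §3]. These groups have cyclic Sylow subgroups. So each irreducible character of $W_1$ extends to its stabilizer in any finite overgroup normalizing $W_1$. By Lemma 2.2, $\eta$ extends to its stabilizer in $C_{\mathcal W}(f)$. The central element $f$ acts by a scalar, which we make trivial by twisting with a character of the degree. ∎

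**Proposition 3.4.** *After replacing $b$ by a $\tilde G$-conjugate, we have $b=(b')^G$. The map $\Omega$ restricts to a bijection*
$$\mathrm{Irr}(\tilde N\mid\mathrm{Irr}_0(b'))\longrightarrow\mathrm{Irr}(\tilde G\mid\mathrm{Irr}_0(b)).$$
*Let $\tilde\chi=\Omega(\tilde\psi)$, and let $\chi\in\mathrm{Irr}_0(b)$ and $\psi\in\mathrm{Irr}_0(b')$ lie below $\tilde\chi$ and $\tilde\psi$. Then:*

*(a) $\mathrm{res}(\chi)=\mathrm{res}(\psi)$ and $\mathrm{bl}(\tilde\psi)^{\tilde G}=\mathrm{bl}(\tilde\chi)$;*

*(b) for $G\le J\le\tilde G$, only one block of $J$ covers $b$ and is covered by $\mathrm{bl}(\tilde\chi)$.*

*Proof.* Put $b_1=(b')^G$, and apply Lemma 3.1 to $\underline\lambda$. By Proposition 3.2 and Theorem 2.4(b), $\tilde G_{b_1}=G\tilde L_{\underline\lambda}$. This group fixes $R\Psi$. We have $(R\Psi)^{\tilde G}=R(\Psi^{\tilde L})$, and $\Psi^{\tilde L}$ is a sum of members of $\mathcal M$. So (3.1) shows that $[\tilde\chi_G,R\Psi]=0$ unless $\tilde\chi=\Omega(\tilde\psi)$ for some $\tilde\psi$, and that then
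$$[\tilde\chi_G,R\Psi]=\pm[\tilde\psi_L,\Psi].\tag{3.2}$$

The restrictions $\tilde\chi_G$ and $\tilde\psi_N$ are multiplicity-free, and $\tilde\chi$ and $\tilde\psi$ have the same stabilizer in $\mathrm{Lin}$. So their constituents satisfy $\tilde G_\chi=G\tilde N_\psi$. The constituents in $b_1$, if there are any, form one $\tilde G_{b_1}$-orbit, and likewise for $b'$.

Divide (3.2) by the orbit length $|\tilde G_{b_1}:\tilde G_\chi|$, and use Lemma 3.1. We find that $\tilde\chi$ lies over some $\chi\in\mathrm{Irr}_0(b_1)$ exactly when $\tilde\chi=\Omega(\tilde\psi)$ with $\tilde\psi$ over some $\psi\in\mathrm{Irr}_0(b')$. In that case $m(\chi)\equiv\pm[\psi_L,\Psi]$. Since $\psi(1)=|N:N_\Psi|\underline\lambda(1)[\psi_L,\Psi]$, the residues agree.

Taking $\tilde\psi=\tilde\psi_{\lambda,1}$ shows, for $p\ge5$, that $\tilde b$ covers $b_1$. For $p=3$ we have $b=b_1$ by construction. So we may assume that $b=b_1$.

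If $p\nmid|Z(G)|$, then $\tilde\psi$ has height zero. The assertion on blocks in (a) then follows from (3.1) and Lemma 3.1 for $\tilde{\mathbf G}$. Otherwise there are two cases. In type $A$ we have $p\mid q-\epsilon$. Each block of $\tilde G$ is then determined by its semisimple $p'$-label [FS82], and the Brauer correspondence respects this label. In type $E_6$ with $p=3$, the group $\tilde G/GZ(\tilde G)$ is a $3$-group. A block over $b$ is then determined by its central character.

For (b), by the Harris–Knörr theorem we may work in $J\cap\tilde N$. Its blocks correspond to the $N$-orbits of blocks of $J\cap\tilde L$, as in Lemma 3.1. After multiplying by an element of $\mathrm{Lin}$, we may assume that $\mathrm{bl}(\tilde\psi)$ covers $\mathrm{bl}(\lambda)$. A block between $b'$ and $\mathrm{bl}(\tilde\psi)$ then comes from a constituent of $\lambda_{J\cap\tilde L}$ over an $N$-conjugate of $\underline\lambda$. By Theorem 2.4(b) it lies over $\underline\lambda$, and only one constituent does so. ∎

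### 3.4. Automorphisms

The next lemma also holds in case (X1), by the same proof.

**Lemma 3.5.** *If a $p$-subgroup $Q\le E$ stabilizes $b$, then $Q$ lies in a defect group of the block of $GQ$ covering $b$.*

*Proof.* This is clear for maximal defect, so let $p\ge5$. Then $Q$ is generated by some $F_0\in\mathbf E$ with $F_0^m=F$, where $m=|Q|$. The number of blocks of $\tilde G$ over $b$ is prime to $p$, so we may take $\tilde b$ to be $Q$-stable. Choose $x\in\tilde GF_0$ in a defect group $\hat D$ of the block of $\tilde GQ$ over $\tilde b$. Put $y=x^m\in\tilde G$.

There is an $x$-stable subgroup $Y\le\hat D\cap\tilde G$ containing $y$ whose connected centralizer is a Levi subgroup containing $Y$. Indeed, $Y=\langle y\rangle$ will do, unless $p=5$ and $y$ has type $A_4A_4$ in $E_8$. In that case take $Y$ of order $25$. This is possible, for otherwise $\hat D=\langle x\rangle$ would be cyclic with proper focal subgroup, and $b$ would be nilpotent.

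The centre $\mathbf Y$ of this Levi subgroup is a torus, on which $x$ acts as a Steinberg map with $m$th power $F$. The norm $\mathbf Y^F\to\mathbf Y^x$ is onto, so $(zx)^m=1$ for some $z\in\mathbf Y^F_p$. The central idempotent $\mathrm{Br}_Y(1_{\tilde b})$ of $\Bbbk N_{\tilde GQ}(Y)$ is supported on the centralizer of the normal $p$-subgroup $\mathbf Y_p^F$. Hence $\mathrm{Br}_{\langle zx\rangle}(1_{\tilde b})\ne0$.

By Lang's theorem, $zx$ is $\tilde G$-conjugate to $F_0$. So $\mathrm{Br}_Q(1_{b^g})\neq0$ for some $Q$-stable $\tilde G$-conjugate $b^g$. The group $\tilde G/\tilde G_b$ has order prime to $p$, so its $Q$-fixed points come from $\tilde{\mathbf G}^{F_0}$. We may therefore take $g$ to centralize $Q$, and then $\mathrm{Br}_Q(1_b)\ne0$. ∎

**Lemma 3.6.** *Let $U$ be a nondegenerate quadratic space of even dimension over $\mathbb F_q$, with $q$ odd. If a $p$-block $B$ of $\mathrm{SO}(U)$ is covered by only one block of $\mathrm O(U)$, then $B$ is stable under the group $\mathrm{CSO}(U)$ of proper similitudes.*

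*Proof.* Let $\gamma$ be a reflection, and let $\delta$ be a proper similitude with non-square multiplier. If a class of $\mathrm{SO}(U)$ is not $\gamma$-stable, its Jordan blocks for the eigenvalues $\pm1$ all have even size. Its centralizer in the algebraic group is then connected, so the class is $\delta$-stable. Thus $(1-\gamma)(1-\delta)$ annihilates all class functions. It follows that each irreducible character of $\mathrm{SO}(U)$ is fixed by $\gamma$ or by $\delta$.

Let $P$ be a defect group of $B$, and put $U_0=C_U(P)$. Then $C_{\mathrm O(U)}(P)=C\times\mathrm O(U_0)$, where $C\le\mathrm{SO}(U)$ is a product of general linear and unitary groups. Also, $\mathrm O(U_0)$ is a direct factor of $N_{\mathrm O(U)}(P)$.

Let $\theta$ be the $\mathrm O(U_0)$-factor of a canonical character of the block over $B$. The hypothesis gives $\theta\cdot\det=\theta$. By the first paragraph, the constituents of $\theta$ on $\mathrm{SO}(U_0)$ are $\mathrm{CSO}(U_0)$-stable. On $[U,P]$ there is a proper similitude with any given multiplier that centralizes $P$ and $C$. Hence some proper similitude of $U$ with non-square multiplier fixes a root of $B$, and so fixes $B$. ∎

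**Proposition 3.7.** *Let $\tilde\chi=\Omega(\tilde\psi)$ be as in Proposition 3.4. There are standard constituents $\chi$ of $\tilde\chi_G$ and $\psi$ of $\tilde\psi_N$ with $\mathrm{bl}(\psi)^G=\mathrm{bl}(\chi)$.*

*Proof.* Suppose first that $\mathbf G$ has type $A$. By Theorem 2.4, every $\tilde N$-orbit that meets $\mathrm{Irr}_0(b')$ has a standard member in $b'$. The ordinary inductive Alperin–McKay condition holds for $b$, by [Ruh22, Theorem C] if $p\ge5$ and by [CS15, Theorem 1.1] if $p=3$. The latter uses our subgroup $N$. For $p\ge5$, induction and [NS14, Theorems B and 7.1] allow us to compare both subgroups with $N_G(D)$.

So $\mathrm{Irr}_0(b)$ and $\mathrm{Irr}_0(b')$ are linked by equivariant bijections with isomorphic character triples. Such bijections preserve stabilizers and extendibility. Hence every $\tilde G$-orbit that meets $\mathrm{Irr}_0(b)$ has a standard member in $b$, as required.

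In the other types, choose any standard constituents $\chi$ and $\psi$. Put $b_1=\mathrm{bl}(\chi)$, $b_2=\mathrm{bl}(\psi)^G$ and $E_0=E_\chi$. The blocks $b_1$ and $b_2$ are $E_0$-stable and conjugate under $\Delta=\tilde G/GZ(\tilde G)$. We may assume that they are distinct. Then $\Delta\ne1$ and $C_E(\Delta)$ is cyclic.

If $E_0$ centralizes $\Delta$, all constituents of $\tilde\chi_G$ are standard, and we are done. If $E_0$ acts nontrivially and irreducibly on $\Delta$, it stabilizes only one conjugate of $b$, a contradiction.

There remains type $D$, with $|\Delta|=4$ and $E_0$ acting on $\Delta$ like a graph automorphism $\gamma$ of order $2$. Choose the natural module $U$ so that $\gamma$ is induced by a reflection. The characters $\chi$ and $\psi$ are trivial on $[Z(G),E_0]$, so we may work in $\bar G=\Omega(U)$.

The only proper nontrivial $E_0$-stable subgroup of $\Delta$ is induced by $\mathrm{SO}(U)$. Since $\mathrm{SO}(U)$ normalizes $\bar GE_0$, it preserves standard characters. So we may assume that $b_1$ and $b_2$ are not $\mathrm{SO}(U)$-conjugate. By Lemma 3.6, a block of $\mathrm{SO}(U)$ over $b_1$ is covered by two blocks of $\mathrm O(U)$.

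Their central characters are nonzero on the class sum of some $x\notin\mathrm{SO}(U)$. So $b_1$ is covered by two blocks of $\bar G\langle x\rangle$. Similitudes with non-square multiplier interchange the two cosets of $\bar G$ outside $\mathrm{SO}(U)$. Therefore some $b_j$ is covered by two blocks of $\bar G\langle\gamma\rangle$. By the Harris–Knörr theorem, the corresponding statement holds for its Brauer correspondent $b_j'$.

All characters of $b_j$ and $b_j'$ are then $\gamma$-fixed, with one extension in each covering block. So $\gamma\in E_0$. As $E_0$ and $\gamma$ act alike on $\Delta$, the constituents of $\tilde\chi$ in $b_j$ and of $\tilde\psi$ in $b_j'$ are $E_0$-fixed. Since $E_0/\langle\gamma\rangle$ is cyclic, any one of them is standard exactly when $E_0$ fixes the two covering blocks. One of them, namely $\chi$ or $\psi$, is standard. Hence all of them are. ∎

**Theorem 3.8.** *The block $b$ is good with residues.*

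*Proof.* For each orbit of characters $\tilde\psi$ under $\hat N$ and $\mathrm{Lin}$, choose a representative and a pair $(\chi,\psi)$ as in Proposition 3.7. Since $\Omega$ is equivariant and both characters are standard, they have the same stabilizer $H$ in $\tilde N\hat N$. Conjugating these pairs gives an equivariant bijection $\mathrm{Irr}_0(b)\to\mathrm{Irr}_0(b')$. It preserves residues by Proposition 3.4.

If $\sigma$ fixes the $\mathrm{Lin}$-orbit of $\tilde\chi$, it acts on the constituents of $\tilde\chi_G$ as a $p$-element of $\tilde G/G$. We claim that it then fixes $\chi$. This is clear if $p\nmid|Z(G)|$. In the remaining cases let $J/G$ be the Sylow $p$-subgroup of $\tilde G/G$. It stabilizes $b$, so $\chi^\sigma=\chi^g$ for some $g\in J$. If $p=3$ and $\mathbf G$ has type $E_6$, then $\chi$ has $3'$-degree, and its $\sigma$-invariance is part of the verification in [RS25] that the transversal of Theorem 2.1 can be taken $\sigma$-stable on $p'$-degree characters. In type $A$, each $\tilde G$-orbit contains exactly one constituent of a suitable generalized Gelfand–Graev character [CS17, §4]. That character is induced from an $\ell$-subgroup, so it is $\sigma$-fixed, and the claim follows.

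The corresponding statement holds for $\psi$. Again we may assume that $p\mid|Z(G)|$. Write $\psi$ as induced from $\hat{\underline\mu}\,\xi$, with $\xi\in\mathrm{Irr}(N_{\underline\mu}/L)$. The group $\tilde L/L$ acts trivially on $Z$, so its Sylow $p$-subgroup fixes every character in $\mathrm{bl}(\underline\mu)$. Thus $\sigma$ stabilizes the $N$-orbit of $\underline\mu$. The members of this orbit in $\mathrm{bl}(\underline\mu)$ number prime to $p$, because $\psi$ has height zero. So $\sigma$ fixes $\underline\mu$, and hence $\hat{\underline\mu}$.

Next, $\xi$ has $p'$-degree, and $N_{\underline\mu}/L$ has $p'$-index in the stabilizer of $\mathrm{bl}(\underline\mu)$. Its Sylow $p$-subgroups are therefore isomorphic to those of $W(\lambda)$. That is, they are Sylow subgroups of a product of symmetric groups or of $W(E_6)$, and are generated by elements of order $p$. Thus they have elementary abelian abelianization. The group $N_{\underline\mu}/L$ involves only smaller simple groups, so Theorem A shows that $\xi$ is $\sigma$-fixed. Hence $\psi$ is $\sigma$-fixed. Since $\Omega$ commutes with $\sigma$, we conclude that $\chi$ is $\sigma$-fixed exactly when $\psi$ is.

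We now use the construction of [Spa12, Lemma 2.11]. Let $\mathcal X$ afford the Clifford correspondent of $\tilde\chi$ on $\tilde G_\chi$. Let $\mathcal Y$ afford an extension of $\chi$ to $GE_\chi$, with $\mathcal X_G=\mathcal Y_G$. Put $\mathcal P(xy)=\mathcal X(x)\mathcal Y(y)$, and define $\mathcal P'$ on $H$ in the same way.

The factor set of $\mathcal P$ is determined by the linear characters by which the elements of $E_\chi$ twist $\tilde\chi$. By equivariance, it equals that of $\mathcal P'$. The scalars on $Z(\tilde G)$ agree by (3.1). So $(\mathcal P,\mathcal P')$ is a central isomorphism.

Suppose that $\chi$ and $\psi$ are $\sigma$-fixed. By Lemmas 3.5 and 1.2, we can take $\mathcal Y$ to have a $\sigma$-fixed character. The same holds locally, since Harris–Knörr correspondents have a common defect group. Then $\mu_{\mathcal P}(xy)=\nu(x)$, where $\tilde\chi^\sigma=\nu\tilde\chi$ with $\nu\in\mathrm{Lin}$. The same formula gives $\mu_{\mathcal P'}$. So the pair is $\sigma$-compatible.

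By Proposition 3.4, the block condition holds for all $G\le J\le\tilde G_\chi$. So the character $\varepsilon$ of Lemma 1.4 is an invariant linear character of a normal subgroup of $E_\chi$. Now $E_\chi$ is abelian, or has a non-central derived subgroup of order $3$. In both cases $\varepsilon$ extends to $E_\chi$. Lemma 1.4(a) and the butterfly theorem complete the proof. ∎

## 4. The remaining simple groups

*Proof of Theorem D.* Let $G$ be the universal cover of the simple group $S$. By Theorem 3.8, only the following cases remain. Data on individual groups are taken from the Atlas.

**Defining characteristic.** Here $b$ has maximal defect and is determined by its central character. The inductive McKay–Navarro condition of [NSV20] holds for $\langle\sigma_1\rangle$, by [Ruh21] for $p\ge5$ and by [RS25] in general. It provides a bijection with $\sigma$-compatible central isomorphisms. Only inner automorphisms centralize a Sylow $p$-subgroup, so $\varepsilon=1$ in Lemma 1.4.

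For $p\ge11$, the $p'$-degrees of $\tilde G$ and of its Borel subgroup are all $\pm1$ modulo $p$. These characters restrict without multiplicities, and the bijection respects diagonal automorphisms. So it preserves residues.

**Self-centralizing Sylow subgroups.** Suppose that $b$ has maximal defect. Suppose also that the centralizer in $S$ of a Sylow $p$-subgroup and the derived subgroup of $\mathrm{Out}(G)_b$ are both $p$-groups. Then $b$ is again determined by its central character, and $\varepsilon$ extends. So [RS25] and Lemma 1.4 show that $b$ is good. This covers

- case (X2);
- for $p=3$, the Tits group and the groups in characteristic $2$ with exceptional multiplier;
- for $p\in\{5,7\}$, the non-cyclic blocks of the Tits group and those that are nontrivial on an exceptional multiplier, except for ${}^2E_6(2)$ with $p=5$.

In the next cases we use one more observation. If $\mathrm{Out}(G)_b$ is cyclic, an equivariant bijection preserving central characters gives central isomorphisms, because invariant characters extend. It then gives block isomorphisms by Lemma 1.4.

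**Cyclic defect groups and cyclic $\mathrm{Out}(G)_b$.** We need this for (X1) and, when $p\ge11$, for the sporadic groups, the Tits group and the exceptional covers.

By [KS16] there is an equivariant bijection with $N=N_G(D)$. By Dade's theory, the exceptional characters on both sides are labelled by the same orbits on $\mathrm{Irr}(D)\setminus\{1\}$, compatibly with automorphisms and with $\sigma$. If there are several such orbits, we match these characters by their labels. The remaining characters are $p$-rational and still form isomorphic $\Gamma$-sets. The resulting bijection preserves residues [IN02, §2]. It is $\sigma$-compatible by Lemmas 3.5 and 1.2 in case (X1), and by Lemma 1.5 otherwise.

**All other blocks.** These belong to alternating or sporadic groups, or are cyclic blocks of the Tits group or of an exceptional cover, or are $5$-blocks of a cover of ${}^2E_6(2)$. In each case $\mathrm{Out}(G)_b$ is a $p'$-group.

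We check that $\sigma$ fixes $\mathrm{Irr}_0(b)$ pointwise and that $D/D'$ is elementary abelian. For alternating groups and their double covers, the character values lie in composita of quadratic fields, and $D$ is a Sylow subgroup of a symmetric group.

For the other groups, the first assertion is read from the character tables. For maximal defect, it holds for all $p'$-degree characters and implies the second [NT19]. For smaller defect we have $p\ge5$, and $D$ has exponent $p$. Indeed, elements of order $p^2$ then occur only in $HN$, $Ly$, $B$ and $M$, with $p=5$, and their fifth powers have $5$-constrained centralizers of $5'$-index.

Let $N_G(D)\le N<G$. By [RSV20, Lemma 1.2] and Theorem A for $N$, the set $\mathrm{Irr}_0(b')$ is also fixed pointwise by $\sigma$. So, by Lemma 1.5, the ordinary inductive Alperin–McKay condition suffices. It holds for alternating groups [Spa13], for cyclic blocks [KS16], and for sporadic groups [Bre]. It remains to treat ${}^2E_6(2)$, and the residues for $p\ge11$.

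Suppose that an extension $\hat G=G.2$ induces $\mathrm{Out}(G)_b$. Let $f_r$ be the number of $\hat G$-fixed members of $\mathrm{Irr}_0(b)$ of residue $r$, and let $s_r$ be the number of interchanged pairs of that residue. Then $b$ has $f_r+2s_r$ height zero characters of residue $r$. The blocks above it have $2f_r+s_{2r}$ height zero characters of residue $2r$. These totals determine all the $4s_r-s_{2r}$, hence all the $s_r$ and $f_r$. So the numerical statements for $G$ and $\hat G$ give an equivariant bijection. The same is true if residues are ignored.

For alternating and symmetric groups and their covers, the numerical statements with residues are proved in [Fon03, Nat09, Gra11]. For the exceptional covers of ${}^2E_6(2)$ with $p=5$, the defect groups are abelian and $|\mathrm{Out}(G)_b|\le2$. There the Alperin–McKay equality follows from the blockwise Alperin weight conjecture [OAI26], by [KR89] and [KM13].

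Finally, for $p\ge11$ the only non-cyclic blocks of sporadic groups are the principal blocks of $J_4$ for $p=11$, and of $M$ for $p=11,13$. These groups have trivial multiplier and no outer automorphisms, and no other block has maximal defect. The required equality of numbers with residues is in [IN02, §5]. ∎

*Proof of Corollary C.* (a) By Theorem A, $|\mathrm{Irr}_0(B)^{\sigma_1}|=|\mathrm{Irr}_0(b)^{\sigma_1}|$. By [RSV20, Lemma 1.2], the latter set consists of the characters of $b$ with $\Phi(D)$ in their kernel. They form a block with the normal defect group $D/\Phi(D)$, so the $k(GV)$-theorem gives the bound. This deduction is due to Vallejo [Val23].

(b) Put $H=N_G(P)$. By Theorem A and [RSV20, Lemma 2.2], the number in question is the class number of
$$H/O_{3'}(H)\Phi(P)\cong(P/\Phi(P))\rtimes T,$$
where $T$ is a $3'$-group acting faithfully. If $|P:\Phi(P)|=9$, then $T$ embeds in the semidihedral group of order $16$, and the class number is $6$ or $9$. The converse follows from the classification of groups with at most nine classes [VV85], as observed in [NRSV21]. ∎
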